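\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PA}{\mathscr{P}}
\newcommand{\Cycl}{\mathrm{Cycl}}
\newcommand{\jump}[1]{[\![#1]\!]}

\title{\textbf{The cyclicity of the period annuli of\\ quadratic reversible systems with two centers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The dehomogenized Loud system $X_\mu=y(x-1)\partial_x+(x+Dx^2+Fy^2)\partial_y$, with $\mu=(D,F)$, has two centers precisely when $-1<D<0$. We prove that, for all these parameters, a quadratic perturbation creates at most three limit cycles from each period annulus, center included, and at most four from both together. The two bounds are sharp. This establishes \.Zo\l\k{a}dek's conjecture on the cyclicity of period annuli for the whole two-parameter family of reversible systems with two centers, where it was known only along some curves of parameters. We also exhibit an explicit open triangle of parameters on which the cyclicity is exactly three.
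\end{abstract}

\section{Introduction and statement of the result}

This paper deals with the limit cycles that a quadratic perturbation can create from the periodic orbits of a reversible quadratic center. Quadratic centers fall into four families: Hamiltonian, generalized Lotka-Volterra $Q_3^{LV}$, codimension four $Q_4$ and reversible $Q_3^R$. Apart from a stratum of codimension one, the last family is represented by the dehomogenized Loud systems
\begin{equation}\label{Loud}
X_\mu\quad\left\{\begin{array}{l}\dot x=-y+xy,\\ \dot y=x+Dx^2+Fy^2,\end{array}\right.\qquad \mu=(D,F)\in\R^2.
\end{equation}
Rojas and Villadelprat \cite{RV} study the critical periodic orbits of \eqref{Loud}, as a counterpart of the question whether a quadratic system has at most four limit cycles, i.e., whether $H(2)=4$. Here we take up the question about limit cycles itself, near the same family. The number of limit cycles that can bifurcate from a period annulus is called its \emph{cyclicity}. \.Zo\l\k{a}dek \cite{Zol} conjectured in 1994 that, for quadratic perturbations of quadratic centers, it never exceeds three. Iliev \cite{Iliev} found the integrals whose zeros have to be counted in each family. The state of the problem is as follows.
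\begin{itemize}
\item The Hamiltonian case was settled in a series of papers, see \cite{HI,Gav,LZ,CLY}. The Lotka-Volterra centers with real invariant lines are treated in \cite{Zol}, and Meng and Zhao \cite{MZ} have recently proved the conjecture for $Q_4$.
\item In the reversible case the orbits are in general transcendental curves and no Picard-Fuchs system is available. To our knowledge the published bounds concern individual systems or one-parameter subfamilies, mostly with algebraic orbits, see \cite{GGI} and the account in \cite{MZ}. For systems with two centers, the closest results to ours are those of Dumortier, Li and Zhang \cite{DLZ}, Iliev, Li and Yu \cite{ILY}, Coll, Li and Prohens \cite{CLP} and Liu \cite{Liu}. Mar\'{\i}n and Villadelprat \cite{MV} study the polycycles that bound the annuli.
\item Yu and Han \cite{YH} obtained four limit cycles, three in one nest and one in the other, by perturbing reversible systems with two centers.
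\end{itemize}

Besides the origin, the only singular point of \eqref{Loud} off the invariant line $\{x=1\}$ is $(-1/D,0)$. It is a center exactly when $\mu$ belongs to
\[
\Lambda:=\{(D,F)\in\R^2:-1<D<0\}.
\]
We write $\Cycl(\mu)$ for the cyclicity of the period annulus of the origin, center included, see Definition~\ref{cycl}. We also consider the open triangle with vertices $(0,\frac13)$, $(0,2)$ and $(-1,2)$,
\[
\T:=\{(D,F)\in\Lambda: F<2,\ 5D+3F>1\}.
\]

\begin{thmx}\label{main}
For every $\mu=(D,F)\in\Lambda$ we have $\Cycl(\mu)\leq3$, and at most four limit cycles bifurcate simultaneously from the two period annuli of $X_\mu$, centers included. Moreover $\Cycl(\mu)=3$ if $\mu\in\T$ and $D+F<1$, whereas $\Cycl(\mu)=2$ if $F\geq2$ or $5D+3F<1$.
\end{thmx}

The bound four is attained by the examples in \cite{YH}. The heart of Theorem~\ref{main} is the upper bound inside $\T$. There the Melnikov functions form a space of dimension three whose elements can have three zeros, so that criteria for the Chebyshev property cannot apply.

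As in the work of Horozov and Iliev \cite{HI} on the Hamiltonian case, we count the inflection points of a plane curve whose coordinates are ratios of integrals. We show that there is at most one. Following Grau, Ma\~nosas and Villadelprat \cite{GMV}, we write each integral as the Abel transform of a function that compares the two ends of an oval. The Abel transform can increase the number of zeros, and to control it we use two new ingredients. First, before the transform is applied, the condition for an inflection is a cubic equation on a pencil of potentials. This allows us to determine the signs of the coefficients of the tangent line at any inflection. Second, for tangent lines with those signs, one end of the oval contributes a log-convex function and the other a log-concave one. This forces all the inflections to be of the same type. No computer algebra is used.

Section~\ref{sec2} contains the definitions, a known result on nests of limit cycles and three lemmas on the Abel transform. Theorem~\ref{main} is proved in Section~\ref{sec3}.

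\section{Definitions and preliminary results}\label{sec2}

We denote by $\PA_\mu$ the period annulus of the center at the origin of $X_\mu$.

\begin{defi}\label{cycl}
Given a compact set $K\subset\R^2$ and $\varepsilon>0$, let $n(K,\varepsilon)$ be the supremum of the number of limit cycles contained in $K$, over all quadratic vector fields whose coefficients are $\varepsilon$-close to those of $X_\mu$. Then $\Cycl(\mu):=\sup_K\inf_\varepsilon n(K,\varepsilon)$, where $K$ ranges over the compact subsets of $\PA_\mu\cup\{0\}$. Simultaneous bifurcation is defined likewise, with $K$ inside the union of the two annuli and the two centers.
\end{defi}

Every limit cycle of a quadratic system surrounds a single singular point, which is a focus. The following result is due to Zhang \cite{Zhang}, and some gaps in its proof were filled by Zegeling \cite{Zeg}. We use it only to pass from the bound three to the bound four.

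\begin{thm}\label{nests}
If a quadratic system has limit cycles around two different foci, then one of the two nests consists of exactly one limit cycle.
\end{thm}

Throughout the paper $W[\,\cdot\,]$ stands for the Wronskian. The \emph{Abel transform} of an integrable function $f$ is
\[
\A f(t):=\int_0^t\frac{f(V)}{\sqrt{t-V}}\,dV.
\]
We shall use the following standard facts.
\begin{itemize}
\item $\A f$ is smooth near any point $h$ near which $f$ is smooth.
\item If, in addition, $f$ has a zero of multiplicity $k$ at $h$, then the first $k$ derivatives of $\A f$ at $h$ are obtained by differentiating under the integral sign.
\item $\A[f']=(\A f)'$ if $f$ is absolutely continuous and $f(0)=0$.
\item The transform of the function equal to $(V-c)^{-1/2}$ for $V>c$ and to zero otherwise is constant for $t>c$.
\end{itemize}
Moreover $\int_0^tf(V)(t-V)^{j-1/2}dV$ is a multiple of the $j$-th primitive of $\A f$. Writing $h-V=(h-t)+(t-V)$ we get
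\begin{equation}\label{shift}
\bigl(\A[(h-V)^if]\bigr)^{(k)}(h)=c_{ik}\,(\A f)^{(k-i)}(h)\quad\text{for }0\leq i\leq k,
\end{equation}
with constants $c_{ik}$. In particular $c_{0k}=1$, $c_{12}=-\frac32$ and $c_{22}=\frac34$.

\begin{lema}\label{moments}
Let $f$ be $V^{1/2}$ times an analytic function on $[0,h]$, and suppose that $M=\A f$ vanishes at $h$ with multiplicity at least $k$. Let $p$ be a polynomial of degree at most $k$ and let $j\leq\min(k,2)$. If $j=2$, assume that $p(0)=0$. Then $\bigl(\A[pf^{(j)}]\bigr)^{(k-j)}(h)=p(h)M^{(k)}(h)$.
\end{lema}

\begin{proof}
For $j=0$ this is \eqref{shift}. The other cases follow from $pf'=(pf)'-p'f$ and $pf''=(pf)''-2(p'f)'+p''f$.
\end{proof}

\begin{lema}\label{positive}
Let $\varphi$ be integrable on $(0,h)$ and smooth near $h$, and let $0<c<h$. Suppose that $\varphi<0$ almost everywhere on $(0,c)$ and that $\sqrt{V-c}\,\varphi(V)\leq\sqrt{h-c}\,\varphi(h)$ on $(c,h)$. Then $(\A\varphi)'(h)>0$.
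\end{lema}

\begin{proof}
Let $\varphi_*$ be equal to $\varphi(h)\sqrt{(h-c)/(V-c)}$ for $V>c$ and to zero otherwise. Then $\varphi-\varphi_*$ is nonpositive and vanishes at $h$. Hence $(\A\varphi)'(h)=-\frac12\int_0^h(\varphi-\varphi_*)(h-V)^{-3/2}dV>0$.
\end{proof}

\begin{lema}\label{test}
Let $f$ be $V^{1/2}$ times an analytic function on $[0,h]$, and let $j\in\{1,2\}$. Suppose that $f^{(j)}$ is positive near $0$ and has at most two zeros in $(0,h]$, counted with multiplicity. Suppose also that $M=\A f$ vanishes at $h$ with multiplicity at least $j+1$. Then $f^{(j)}$ has two simple zeros $V_1<V_2$ in $(0,h)$. Moreover $M^{(j+1)}(h)>0$ provided that
\begin{equation}\label{maxcond}
\sqrt{V-V_2}\;V^j(V-V_1)f^{(j)}(V)\ \text{ attains its maximum over $[V_2,h]$ at $h$.}
\end{equation}
This condition holds in particular if $V^{j+3/2}f^{(j)}$ is increasing on $[V_2,h]$.
\end{lema}

\begin{proof}
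Suppose that $f^{(j)}$ changes sign at most once in $(0,h)$, say at $V_1$, where $V_1=h$ if there is no change. Then $\A[V^{j-1}(V-V_1)f^{(j)}](h)<0$, which contradicts Lemma~\ref{moments} with $k=j$. This proves the first assertion. For the second one take $p=V^j(V-V_1)$. Lemma~\ref{positive} applies to $pf^{(j)}$ with $c=V_2$, and Lemma~\ref{moments} with $k=j+1$ gives $p(h)M^{(j+1)}(h)>0$.
\end{proof}

\section{Proof of Theorem A}\label{sec3}

We set
\[
r=-D,\qquad \rho=r(1-r),\qquad \lambda=F-1,\qquad m=F-r,\qquad \nu=5r-3F+1.
\]
Thus $\Lambda=\{0<r<1\}$ and $\T=\{\mu\in\Lambda:F<2,\ \nu<0\}$. The coordinate $v=x/(1-rx)$ maps $\{x<1\}$ onto $J=\bigl(-\frac1r,\frac1{1-r}\bigr)$. On $J$ we define
\[
a=1+rv,\quad b=1-(1-r)v,\quad z=\frac ba=1-x,\quad B=a^{2F-2}b^{-2F},\quad \omega=\frac{z^\lambda}B=a^{3-3F}b^{3F-1}.
\]
System \eqref{Loud} has the integrating factor $z^{-2F-1}$ and the first integral $H=\frac12z^{-2F}y^2+V$, where $V(0)=0$ and
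\[
dV=z^{-2F-1}x(1-rx)\,dx=\frac{vB}{ab}\,dv.
\]
Let $h_0\in(0,\infty]$ be the smaller of the limits of $V$ at the ends of $J$. Then $\PA_\mu$ consists of the ovals $\{H=h\}$ with $0<h<h_0$. Each level $V\in(0,h_0)$ is taken at two points $v_-<0<v_+$. Given a function $Y$ on $J\setminus\{0\}$, we regard
\[
Y_\pm:=Y(v_\pm)\quad\text{and}\quad\jump Y:=Y_+-Y_-
\]
as functions of $V$. A prime on a function of $v$ also denotes the derivative with respect to $V$.

We call $\{v>0\}$ and $\{v<0\}$ the \emph{right} and \emph{left sides} of $J$. The variable $s=1/v$ ranges over $s>1-r$ on the right side and over $s<-r$ on the left side. We put
\[
P=(s+r)(s+r-1)>0\quad\text{and}\quad \partial=B\frac d{dV}=\frac{ab}v\frac d{dv}=-sP\frac d{ds}.
\]
On each side, \emph{increasing} and \emph{decreasing} refer to growing $|v|$, that is, to the sign of $\partial$. A positive function $Y$ is called \emph{log-convex} if $\partial^2\log Y\geq0$, and \emph{log-concave} if $\partial^2\log Y\leq0$. Sums and products of log-convex functions are log-convex. We have
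\begin{equation}\label{logs}
\partial\log z=-s,\qquad \partial\log B=2(ms+\rho),\qquad \partial\log\omega=(2r+1-3F)s-2\rho.
\end{equation}

Let $(s_1,s_2)=(-r,2-r-F)$ if $F\geq1$, and $(s_1,s_2)=(1-r,1-r-F)$ if $F<1$. Note that $s_1,s_2\in[-r,1-r]$ when $0\leq F\leq2$. We consider the functions
\[
\Theta_0=z^\lambda(s-s_1),\qquad \Theta_1=\frac{1-z^\lambda}\lambda,\qquad \Theta_2=\Theta_1-z^\lambda v,
\]
where $\Theta_1=-\log z$ if $\lambda=0$. With $l:=F-2r+\rho v$, it follows from \eqref{logs} that
\begin{gather}
\Theta_0'=-\omega s(s-s_1)(s-s_2),\qquad \Theta_1'=\omega s,\qquad \Theta_2'=\omega l,\label{derivs}\\
\partial\log|\omega l|=-3\rho+m\,\frac{\nu s-2\rho}{l}.\label{omegal}
\end{gather}
Finally, for $j=0,1,2$, we define
\[
u_j=\jump{\Theta_j},\qquad f_j(V)=\int_0^Vu_j,\qquad M_j(h)=\A f_j(h)=2\int_0^hu_j\sqrt{h-V}\,dV.
\]
Each $f_j$ is $V^{1/2}$ times an analytic function on $[0,h_0)$, and so $M_j$ is analytic on $[0,h_0)$. If $m=0$, then $B=1+2\rho V$ and $\omega l=-FB^{-3/2}$, so that $f_2\equiv0$. Therefore $f_2/m$ and $M_2/m$ are analytic in $\mu$.

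As $V\to0$, $f_0$ and $f_1$ are asymptotic to positive multiples of $V^{1/2}$ and $V^{3/2}$. By \eqref{omegal}, the derivative of $\omega l$ with respect to $v$ at $v=0$ is $m\nu$. Hence $f_2/m=(C\nu+O(V))V^{5/2}$ with $C>0$. If $\nu=0$ and $\mu\in\Lambda$, then $m>0$ and $l(0)>0$, and $(\log\omega l)'=-\rho(3+2m/l)/B$ has positive derivative with respect to $v$ at $v=0$. In that case $f_2/m$ is asymptotic to a positive multiple of $V^{7/2}$.

\begin{lema}\label{ratio}
Let $w$ be a positive function on $J$ with $dw/dv\neq0$. Let $\psi$ have the sign of $v$, with $\partial|\psi|<0$ on both sides. Then $\jump{w\psi}/|\jump w|$ has negative derivative. Moreover
\begin{equation}\label{order2}
u_0,\ u_1,\ u_1'>0,\qquad (u_0/u_1)'<0,\qquad W[f_0,f_1],\ W[M_0,M_1],\ W[M_0',M_1']>0.
\end{equation}
\end{lema}

\begin{proof}
If $w_+>w_-$, the quotient equals $|\psi_+|+(|\psi_+|+|\psi_-|)/(w_+/w_--1)$, which has negative derivative. The other case is symmetric. Taking $w=z^\lambda$ we get $(u_0/u_1)'<0$ for $\lambda\neq0$. This inequality is clear for $\lambda=0$, and so is the positivity of $u_0$, $u_1$ and $u_1'$.

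Fix $h$ and let $\varphi=u_1(1-\xi u_0/u_1)$ with $\xi=M_1'(h)/M_0'(h)$. Since $\A\varphi(h)=0$, the function $\varphi$ is negative up to some $c<h$, and positive and increasing afterwards. Lemma~\ref{positive} gives $W[M_0',M_1'](h)>0$. The other two Wronskians are positive because $f_j$ and $M_j$ vanish at $0$ and the ratios of their derivatives are increasing.
\end{proof}

Consequently the two plane curves
\[
V\longmapsto\Bigl(\frac{f_1}{f_0},\frac{f_2}{mf_0}\Bigr)\qquad\text{and}\qquad h\longmapsto\Bigl(\frac{M_1}{M_0},\frac{M_2}{mM_0}\Bigr)
\]
are graphs of analytic functions, starting at the origin with zero slope. We denote the second derivatives of these two functions by $\delta(V)$ and $\Delta(h)$, respectively. By the expansions above, $\delta(0)$ and $\Delta(0)$ are positive multiples of $\nu$. If $\nu=0$, both functions have a simple zero at $0$ with positive derivative.

When $m\neq0$, the tangent line to either curve at a point corresponds to a combination
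\begin{equation}\label{tangent}
f=f_2+\alpha f_1-\beta f_0\qquad\text{or}\qquad M=\A f=M_2+\alpha M_1-\beta M_0
\end{equation}
with a multiple zero at that point. A zero of $\delta$ or $\Delta$ of multiplicity $k$ is a zero of $f$ or $M$, respectively, of multiplicity $k+2$. At the \emph{first} positive zero, convexity shows that $\alpha$ and $\beta$ both have the sign of $-m\nu$, provided that $\nu\neq0$. For $\lambda\neq0$ we also note that
\begin{equation}\label{fprime}
f'=-\jump{\,z^\lambda\bigl(v+\tfrac{1+\alpha}\lambda+\beta(s-s_1)\bigr)}.
\end{equation}

The next reduction is essentially contained in \cite{Iliev} and rests on Bautin's division argument \cite{Bautin}. We include a proof because our normal form is different.

\begin{lema}\label{reduction}
Let $\mu\in\Lambda$. If $\Delta$ has at most $k$ zeros in $[0,h_0)$, counted with multiplicity, then $2\leq\Cycl(\mu)\leq k+2$. If $\Delta$ has a simple zero in $(0,h_0)$, then $\Cycl(\mu)\geq3$.
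\end{lema}

\begin{proof}
Let $\mathcal M$ be the span of $M_0$, $M_1$ and $M_2/m$. The first order Melnikov function of a quadratic perturbation $Z$ is $\iint_{H\leq h}\operatorname{div}(z^{-2F-1}Z)$. By symmetry in $y$, these functions span the same space as $I_0$, $I_1$, $(2F+1)I_{-1}$ and $(2F+1)G$, where
\[
I_j=\iint_{H\leq h}z^{j-2F-1}\,dx\,dy=2\sqrt2\int_0^h\jump{z^{\lambda+j}ab/v}\sqrt{h-V}\,dV,\qquad
G=\iint_{H\leq h}z^{-2F-2}y^2\,dx\,dy=\sqrt2\,M_1.
\]
The last equality is an integration by parts. The polynomials $z^jab$, $j=-1,0,1$, form a basis of the polynomials in $v$ of degree at most two. Hence all the Melnikov functions lie in $\mathcal M$. Moreover, locally in $\mu$, one can choose three of them whose determinant in the above basis is $(2F+1)m$ times a nonvanishing factor.

An affine change and a rescaling of time, analytic in the coefficients, bring any quadratic field near $X_\mu$ to the form
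\[
\dot\zeta=(i+\varepsilon_0)\zeta+i\bigl(A_1\zeta^2+A_2\zeta\bar\zeta+A_3\bar\zeta^2\bigr).
\]
For $X_\mu$ itself, $4A_1=D-F-1$, $2A_2=m$ and $4A_3=D-F+1$. By a rotation we make $A_1$ real, or $A_2$ if $A_1$ vanishes at $X_\mu$. Let $\varepsilon_1,\varepsilon_2$ be the imaginary parts of the other two coefficients, in order. The fields with $\varepsilon_0=\varepsilon_1=\varepsilon_2=0$ are, up to scaling, the Loud systems near $X_\mu$.

If $m=0$, put $\eta=\operatorname{Re}A_2$. If $2F+1=0$, put $\eta=\operatorname{Re}A_2-2A_1$. In these two cases $A_1\neq0$, and the fields with $\varepsilon_0=\varepsilon_1=\eta=0$ have a center too, of Lotka-Volterra or Hamiltonian type respectively. In all other cases put $\eta=1$. The displacement map on the $x$-axis can then be written as
\[
d=\varepsilon_0d_0+\varepsilon_1d_1+\eta\varepsilon_2d_2,
\]
with analytic $d_j$. At each Loud system near $X_\mu$, the functions $d_0,d_1,\eta d_2$, multiplied by $dV/dx$, span the space of Melnikov functions. Comparing determinants, we see that at $X_\mu$ the functions $d_0,d_1,d_2$, multiplied by $dV/dx$, form a basis of $\mathcal M$.

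Thus the limits of the normalized displacement maps are precisely the functions $M/(dV/dx)$ with $0\neq M\in\mathcal M$. A zero of $M$ in $(0,h_0)$ of multiplicity $j$ gives rise to at most $j$ limit cycles, and to exactly one if $j=1$. If $M/h$ vanishes at $h=0$ with multiplicity $j$, then $d$ has at most $2j+1$ zeros near $x=0$, and so there are at most $j$ small limit cycles. Finally the zeros of $M/M_0$ are the intersections of a straight line with the second curve above. The lemma follows by Rolle's theorem, and by taking suitable secant lines for the lower bounds.
\end{proof}

Our next task is to describe the shape of $f'$ and $f''$ when $\alpha,\beta>0$. It relies on the following comparison between the two sides.

\begin{lema}\label{compare}
Let $\mu\in\Lambda$ with $m>0$, and let $Y$ be analytic on $J\setminus\{0\}$. Assume that:
\begin{enumerate}[$(i)$]
\item on the right side, $Y$ is positive and log-convex, and $\partial Y<0$;
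\item on the left side, $Y$ is negative near $0$, and $\{Y>0\}$ is an interval, possibly empty, on which $Y$ is log-concave and $m+\rho v\geq0$.
\end{enumerate}
Then $\jump Y$ is positive near $0$ and has at most two zeros, counted with multiplicity. If there are two simple zeros, then after the second one $Y_-/Y_+$ decreases as long as it is positive.
\end{lema}

\begin{proof}
All the zeros lie in the interval where $Y_->0$, and there we consider $\psi=\log(Y_+/Y_-)$. On both sides,
\[
B^2(\log Y)''=\partial^2\log Y-\partial\log B\cdot\partial\log Y.
\]
At a critical point of $\psi$ we have $(\log Y_-)'=(\log Y_+)'<0$. By \eqref{logs}, $\partial\log B$ is positive at $v_+$ and nonpositive at $v_-$. Hence $(\log Y_+)''>0\geq(\log Y_-)''$ at that point. So every critical point of $\psi$ is a nondegenerate minimum, and there is at most one.
\end{proof}

On the left side we write $\sigma=-s>r$. There $P=(\sigma-r)(\sigma+1-r)$ and $\partial=-\sigma P\,d/d\sigma$. For $\sigma_0\geq r$, division of polynomials gives
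\begin{equation}\label{Pbounds}
\frac{d}{d\sigma}\,\frac{P}{\sigma-\sigma_0}\leq1\quad\text{for all real $\sigma\neq\sigma_0$},\qquad\text{and}\qquad \frac{dP}{d\sigma}>\sigma\quad\text{for $\sigma>r$}.
\end{equation}

\begin{lema}\label{factors}
The following holds for $\mu\in\Lambda$:
\begin{enumerate}[$(a)$]
\item If $s_0\in[-r,1-r]$, then $|s-s_0|$ is decreasing and log-convex on both sides.
\item If $\sigma_0\geq r$, then on the left side the functions $\sigma^2/(\sigma-\sigma_0)$, $1/(\sigma_1-\sigma)$ and $(\sigma-r)/\sigma$ are log-convex wherever they are positive.
\item Let $m>0$, $n=F+r-1$, $N=s(s+n)$ and $\theta=\frac{nP}{(s+n)N}$. On the right side, $\theta$ lies between $0$ and $n/F<1$, and $\partial\log V\geq\bigl(2-\max(0,n/F)\bigr)N\geq N$.
\end{enumerate}
\end{lema}

\begin{proof}
For $(a)$, note that $-\partial\log|s-s_0|=sP/(s-s_0)$ is positive and grows with $|s|$ on each side. For $(b)$, applying $\partial\log$ to the three functions gives
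\[
-P+\frac{\sigma_0P}{\sigma-\sigma_0},\qquad -\frac{\sigma P}{\sigma_1-\sigma}\qquad\text{and}\qquad -r(\sigma+1-r).
\]
All of them decrease as $\sigma$ grows, the first one by \eqref{Pbounds}. For $(c)$, we have $N-P=ms+\rho>0$ and $s+n>F$, which gives the bounds on $\theta$. Moreover $\partial(B/N)=(2-\theta)B=(2-\theta)\partial V$, and we integrate this identity from $v=0$.
\end{proof}

In the next statement the exponent $\lambda$ is not required to equal $F-1$.

\begin{prop}\label{first}
Let $0<r<1\leq F$, $r<\lambda\leq F$, $c\geq1/\lambda$ and $\beta>0$. Suppose that either $c\leq1/r$ or $\lambda\geq1$, and let $Y=z^\lambda\bigl(v+c+\beta(s+r)\bigr)$. Then $\jump Y$ is positive near $0$ and has at most two zeros, counted with multiplicity. If there are two simple zeros, then $V^{5/2}\jump Y$ is increasing after the second one.
\end{prop}

\begin{proof}
Put $w=z^\lambda(v+c)$. Suppose first that $c>1/r$ and $\lambda\geq1$. Then $w=z^{\lambda-1}b/r+(c-1/r)z^\lambda$ has $dw/dv<0$, and Lemma~\ref{ratio} applies with $\psi=a/(v(v+c))$. It shows that $\jump Y=\jump w+\beta\jump{w\psi}$ has at most one zero, which is simple.

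Suppose now that $\sigma_0:=1/c$ belongs to $[r,\lambda]$. We have $\partial\log w=-\lambda s+\sigma_0P/(s+\sigma_0)$. By \eqref{Pbounds}, its derivative with respect to $s$ is at most $\sigma_0-\lambda\leq0$. Its value at $s=1-r$ is negative. Hence $w$ is decreasing and log-convex on the right side, and log-concave where it is positive on the left side. Since $z^\lambda(s+r)$ is also decreasing and log-convex on the right side, condition $(i)$ of Lemma~\ref{compare} holds.

On the left side, $Y$ can be positive only for $\sigma>\sigma_0$. There $Y=w(1-q)$ with $q=\beta\sigma_0\sigma(\sigma-r)/(\sigma-\sigma_0)$. By Lemma~\ref{factors}, $q$ is log-convex, so that $\partial^2(1-q)\leq0$. As $m+\rho v>F-1\geq0$, condition $(ii)$ holds too. This bounds the number of zeros.

On the right side, $Y$ divided by $z^\lambda(s+r)$ is increasing, and
\[
-\partial\log\bigl(z^\lambda(s+r)\bigr)=s(s+r-1+\lambda)\leq N\leq\partial\log V.
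\]
Hence $VY_+$ is increasing. With Lemma~\ref{compare}, this proves the last assertion as long as $Y_->0$. Afterwards $-Y_-$ is increasing. Indeed, on the left side $z^\lambda$ is increasing, and $-z^{-\lambda}Y=|v|-c+\beta(|v|^{-1}-r)$ is a convex function of $|v|$ which has already passed its interval of negativity.
\end{proof}

The following result is the main step of the proof.

\begin{prop}\label{second}
Let $\mu\in\T$, and consider $f$ and $M$ as in \eqref{tangent}, with $\alpha,\beta>0$ and $\alpha r\geq F-1-r$. Then:
\begin{enumerate}[$(a)$]
\item $f''$ is positive near $0$ and has at most two zeros, counted with multiplicity.
\item If $M(h)=M'(h)=M''(h)=0$ for some $h\in(0,h_0)$, then $M'''(h)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
In $\T$ we have $\frac13<F<2$, $\nu<0$, $F-2r>0$ and $m>0$. By \eqref{derivs}, $f''=\jump Y$ with
\[
Y=\omega l+\alpha\,\omega s+\beta Y_0,\qquad Y_0:=\omega s(s-s_1)(s-s_2).
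\]

To prove $(a)$ we verify the hypotheses of Lemma~\ref{compare}. On the right side, \eqref{omegal} shows that $\partial\log(\omega l)$ is negative and increasing. The same is true of
\[
\partial\log(\omega s)=-\bigl(s^2+(3F-2)s+\rho\bigr),
\]
because the polynomial in brackets equals $(1-r)(3F-1)>0$ at $s=1-r$ and its derivative is at least $3F-2r>0$. By Lemma~\ref{factors}$(a)$, it is also true of $\partial\log Y_0$. Thus $(i)$ holds.

On the left side $Y_0<0$, so $Y$ can be positive only where
\[
l+\alpha s=-\bigl(\alpha\sigma^2-(F-2r)\sigma+\rho\bigr)/\sigma
\]
is positive. There $m+\rho v=l+r>0$. At $\sigma=r$ we have $l+\alpha s=F-1-r-\alpha r\leq0$. Hence the set $\{l+\alpha s>0\}$, unless it is empty, is an interval $\sigma_0<\sigma<\sigma_1$ with
\[
\sigma_0\geq r\qquad\text{and}\qquad\frac{\sigma_0\sigma_1}{\sigma_0+\sigma_1}=\frac{\rho}{F-2r}.
\]
On this interval $Y=w(1-q)$, where
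\[
w=\alpha\omega\,\frac{(\sigma-\sigma_0)(\sigma_1-\sigma)}\sigma\qquad\text{and}\qquad q=\frac\beta\alpha\,\frac{\sigma^2}{\sigma-\sigma_0}\,\frac{|s-s_1|\,|s-s_2|}{\sigma_1-\sigma}.
\]
By Lemma~\ref{factors}, $q$ is log-convex. On the other hand,
\[
\partial\log w=(3F-1-2r)\sigma-2\rho-\frac{\sigma_0P}{\sigma-\sigma_0}+\frac{\sigma P}{\sigma_1-\sigma}.
\]
By \eqref{Pbounds}, the derivative of this expression with respect to $\sigma$ is at least
\[
3F-1-2r-\sigma_0+\frac{\sigma_0^2}{\sigma_1}\;\geq\;3F-1-2r-\frac{\rho}{F-2r}\;=\;-\frac{m\nu}{F-2r}\;>\;0.
\]
So $w$ is log-concave, $(ii)$ holds and $(a)$ follows.

We turn to $(b)$, for which we need to bound the decay of $Y_+$. On the right side $Y/Y_0$ is increasing. In the notation of Lemma~\ref{factors}$(c)$,
\[
-\partial\log Y_0\leq3N-r(s+r-1)\leq3N\ \text{ if }F\geq1,\qquad -\partial\log Y_0=(3-\theta)N\ \text{ if }F<1.
\]
In the second case $-2<n/F<\frac25$. So $(3-\theta)N$ is at most $5N\leq\frac52\partial\log V$ if $n\leq0$, and at most $3N\leq\frac{15}8\partial\log V$ if $n>0$. Therefore
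\begin{equation}\label{decay}
V^3Y_+\text{ is increasing, and so is $V^{5/2}Y_+$ if $F<1$.}
\end{equation}
On the left side we shall use that
\[
R:=-Y/\omega=\rho|v|-(F-2r)+\alpha\sigma+\beta\sigma(\sigma+s_1)(\sigma+s_2)
\]
is a convex function of $|v|=1/\sigma$.

By Lemma~\ref{test}, $f''$ has two simple zeros $V_1<V_2$ in $(0,h)$. They lie in the interval $(V_a,V_b)$ where $Y_->0$. By \eqref{decay} and Lemma~\ref{compare}, $V^3\bigl(Y_+-\max(Y_-,0)\bigr)$ is increasing after $V_2$. So Lemma~\ref{test} proves $(b)$ if $h\leq V_b$. If $h>V_b$, the same lemma reduces $(b)$ to showing that
\begin{equation}\label{remaining}
\sqrt{V-V_2}\;V^2(V-V_1)\,|Y_-|\ \text{ attains its maximum over $[V_b,h]$ at $h$.}
\end{equation}
Beyond $V_b$ the function $R$ is increasing, by convexity. If $F\geq1$, then $\omega$ is increasing on the left side too, and \eqref{remaining} holds.

It remains to treat the case $F<1$ and $h>V_b$. By \eqref{fprime}, $f'=\jump\Theta$ with
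\[
\Theta=z^\lambda\bigl(c-v-\beta(s+r-1)\bigr),\qquad c=\frac{1+\alpha}{1-F}>\frac1{1-r},
\]
and $\Theta'=Y$. On the left side $\Theta=z^\lambda U>0$, where $U=c+|v|+\beta b/|v|$. Let $\Psi=\Theta_-^{-2}$. Since $\omega z^{-3\lambda}=b^2$, we get
\[
\Psi'=\frac{2b^2R}{U^3}=2\Bigl(\frac b{c+|v|}\Bigr)^{2}\,\frac R{c+|v|}\,\Bigl(\frac{c+|v|}U\Bigr)^{3}.
\]
Beyond $V_b$ the three factors are positive and increasing. For the first one this is because $c(1-r)>1$. For the second one it is because $R$ is convex in $|v|$ and vanishes at $V_b$. For the third one it is because $b/|v|$ is decreasing. Thus $\Psi$ decreases on $(V_a,V_b)$, and it is increasing and convex afterwards. Writing its tangent line at $h$ as $\Psi'(h)(V-V_*)$, with $V_*<h$, we have
\begin{equation}\label{above}
\Psi(V)\geq\Psi'(h)(V-V_*)\quad\text{for }V\in[V_a,h].
\end{equation}

Suppose that $V_*\leq V_1$. On $[V_b,h]$ we have $|Y_-|=\frac12\Psi'\Psi^{-3/2}\leq\frac12\Psi'(h)^{-1/2}(V-V_*)^{-3/2}$, with equality at $h$. Since $\sqrt{V-V_2}\,(V-V_1)(V-V_*)^{-3/2}$ is increasing, \eqref{remaining} holds.

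Suppose finally that $V_*>V_1$, so that $V_*>V_a$. In this case we argue directly with $A_\pm=\A\Theta_\pm$. As $M'=A_+-A_-$, at $h$ we have $A_+=A_->0$ and $A_+'=A_-'$, and we must show that $A_+''>A_-''$. Let $\Theta_*$ be equal to $\bigl(\Psi'(h)(V-V_*)\bigr)^{-1/2}$ for $V>V_*$ and to zero otherwise. Its Abel transform is constant near $h$. The difference $\Theta_--\Theta_*$ is positive on $(0,V_*)$, nonpositive on $(V_*,h)$ by \eqref{above}, and has a double zero at $h$. With $\gamma=\frac{3h}{2(h-V_*)}-\frac12>1$ we obtain, at $h$,
\[
h^2A_-''+\bigl(\gamma+\tfrac12\bigr)hA_-'=\frac{3h^2}{4}\int_0^h(\Theta_--\Theta_*)\,\frac{V-V_*}{h-V_*}\,\frac{dV}{(h-V)^{5/2}}<0.
\]
For the right side we write $A_+(t)=\int_0^1\varphi(t\xi)\bigl(\xi(1-\xi)\bigr)^{-1/2}d\xi$ with $\varphi=\sqrt V\,\Theta_+$. By \eqref{decay},
\[
\Bigl(V\frac d{dV}+\gamma\Bigr)\Bigl(V\frac d{dV}-\frac12\Bigr)\varphi=\Bigl(V\frac d{dV}+\gamma\Bigr)\bigl(V^{3/2}Y_+\bigr)\geq0.
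\]
Hence $h^2A_+''+(\gamma+\frac12)hA_+'\geq\frac\gamma2A_+>0$ at $h$. Subtracting the two inequalities gives $M'''(h)>0$.
\end{proof}

In order to apply Proposition~\ref{second} we must know that $\alpha$ and $\beta$ are positive at \emph{every} zero of $\Delta$, and not only at the first one. We shall deduce this from the shape of $\delta$. The definition of $\delta$ and the assertions on $f_j$ in Lemma~\ref{ratio} remain valid for $r=0$ and $r=1$. For $r\in[0,1]$, the \emph{width} $\kappa=z_-/z_+$ increases from $1$ to $\infty$ with $V$, and we now regard $\delta$ as a function of $(r,\kappa)$.

\begin{lema}\label{pencil}
Let $0<F<2$ with $F\neq\frac13$ and $F\neq1$, and fix $\kappa>1$. If $F<\frac13$, then $\delta>0$ for all $r\in[0,1]$. If $F>\frac13$, then $\delta$ vanishes for exactly one $r\in[0,1]$, which is neither $0$ nor $1$.
\end{lema}

\begin{proof}
We first claim that, for $r=0$ and $r=1$, the function $\delta$ has the sign of $\nu$ at all levels. In these cases $l$ is a nonzero constant, and $\omega$ equals $b^{3F-1}$ or $a^{3-3F}$, so that $d\omega/dv\neq0$. Suppose that $\delta$ has a first zero $V_0$, and consider the tangent combination $f$ there. Since $\alpha$ and $\beta$ have the same sign, Lemma~\ref{ratio} with $w=\omega$ shows that $f''/|\jump\omega|$ is strictly monotone. But $f(0)=0$ and $V_0$ is a triple zero of $f$, so $f''$ has two distinct zeros in $(0,V_0]$. This contradiction proves the claim.

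Now fix $0<z_1<z_2$ with $z_2/z_1=\kappa$. Let $\mathcal Q$ be the plane of polynomials $Q$ of degree at most two for which $w=z^{-2F-1}Q$ has zero integral over $[z_1,z_2]$. Put
\[
\mathbf e(z)=z^{-F-2}(1,z,z^2),\qquad \mathbf f=\int_{z_1}^{z_2}\mathbf e\,dz,\qquad \mathcal X=w(z_2)\frac{\partial}{\partial z_1}+w(z_1)\frac\partial{\partial z_2},
\]
where $Q$ is kept fixed when differentiating. Then $K(Q)=\det(\mathbf f,\mathcal X\mathbf f,\mathcal X^2\mathbf f)$ is a cubic form on $\mathcal Q$. We study it on the sector $S=\{Q(z_1)<0<Q(z_2)\}$.

Let $E_{ij}(\gamma)=\int_{z_1}^{z_2}z^{-\gamma}(z_2-z)^i(z-z_1)^jdz$. The two boundary rays of $S$ are spanned by
\[
Q_1=(z-z_1)\bigl(E_{11}\,(z-z_1)-E_{02}\,(z_2-z)\bigr)\quad\text{and}\quad Q_2=(z_2-z)\bigl(E_{20}\,(z-z_1)-E_{11}\,(z_2-z)\bigr),
\]
with the $E_{ij}$ evaluated at $\gamma=2F+1$. Denoting derivatives in $z$ by a dot, we have
\begin{align*}
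K(Q_1)&=w(z_2)^2\det\bigl(\mathbf f,\ \mathbf e(z_1),\ w(z_2)\dot{\mathbf e}(z_1)-\dot w(z_1)\mathbf e(z_2)\bigr),\\
K(Q_2)&=w(z_1)^2\det\bigl(\mathbf f,\ \mathbf e(z_2),\ w(z_1)\dot{\mathbf e}(z_2)-\dot w(z_2)\mathbf e(z_1)\bigr).
\end{align*}
By Vandermonde's formula these are positive multiples of $R_1(2F+1)-R_1(F+2)$ and $R_2(F+2)-R_2(2F+1)$, respectively, where
\[
R_1(\gamma)=\frac{z_1^\gamma E_{11}(\gamma)}{z_2^\gamma E_{02}(\gamma)}\qquad\text{and}\qquad R_2(\gamma)=\frac{z_2^\gamma E_{11}(\gamma)}{z_1^\gamma E_{20}(\gamma)}.
\]
Since $z_1^\gamma E_{ij}$ decreases and $z_2^\gamma E_{ij}$ increases with $\gamma$, the function $R_1$ decreases and $R_2$ increases. So $K(Q_1)$ and $K(Q_2)$ both have the sign of $1-F$. Being cubic, $K$ vanishes on at most two rays of $S$, counted with multiplicity.

Each $Q\in S$ has a unique root $z_0$ in $(z_1,z_2)$, and $Q(z_0z)$ is a positive multiple of $(z-1)(1-r+rz)$ for some real $r$, which depends analytically on $Q$. Recall that $dV=z^{-2F-1}(z-1)(1-r+rz)\,dz$. Hence each $r\in[0,1]$ is attained on exactly one ray, the one for which $(z_1,z_2)=z_0\cdot(z_+,z_-)$ at the level of width $\kappa$. These rays form a closed subsector of $S$. On it, $\mathcal X$ is a nonzero multiple of $d/dV$ along the pairs of points with equal potential. As $\lambda\neq0$, the components of $\mathbf f$ are related to $f_0,f_1,f_2$ by an invertible matrix. Therefore $K$ equals $m\delta$ times a nonvanishing analytic factor on this subsector.

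It follows that $m\delta$ has at most two zeros on the subsector, counted with multiplicity. If $F<1$, one of them comes from $m$, and $\delta$ has at most one. By the claim, $\delta$ is positive at both ends if $F<\frac13$, and has opposite signs at the two ends if $F>\frac13$. The lemma follows by parity.
\end{proof}

\begin{prop}\label{shape}
Let $\mu\in\Lambda$ with $0<F<2$. If $\mu\notin\T$, then $\delta\geq0$ on $(0,h_0)$. If $\mu\in\T$, there is $V^*\in(0,h_0]$ such that $\delta\leq0$ on $(0,V^*)$ and $\delta\geq0$ on $(V^*,h_0)$.
\end{prop}

\begin{proof}
The cases $F=\frac13$ and $F=1$ follow from the others by taking limits, and the case $F<\frac13$ is in Lemma~\ref{pencil}. So let $F>\frac13$ with $F\neq1$, and put $r^*=(3F-1)/5$. Then $\mu\in\T$ if and only if $r<r^*$.

For $0<r<r^*$ the first zero $V_0$ of $\delta$, if it exists, is simple. Indeed, the tangent combination $f$ at $V_0$ has $\alpha,\beta>0$. Since $f(0)=0$, the function $f'$ has at least three zeros in $(0,V_0]$, counted with multiplicity. By \eqref{fprime} and Proposition~\ref{first}, this excludes $\alpha r<F-1-r$. If $V_0$ were not simple, then $f''$ would also have three zeros, contrary to Proposition~\ref{second}$(a)$.

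Consequently the set of $r\in(0,r^*)$ for which $\delta$ has a zero is open, and on it the width $\kappa_1(r)$ of the first zero is continuous. By the behaviour of $\delta$ at $V=0$, this set has a component of the form $(r_\infty,r^*)$, and $\kappa_1(r)\to1$ as $r\to r^*$. Moreover $\kappa_1(r)\to\infty$ as $r\to r_\infty$. Otherwise $\delta$ would have a zero for $r=r_\infty$, which is impossible by maximality if $r_\infty>0$, and by Lemma~\ref{pencil} if $r_\infty=0$.

So $\kappa_1$ takes every value in $(1,\infty)$. By Lemma~\ref{pencil}, its graph is the whole zero set of $\delta$ in $[0,1]\times(1,\infty)$. Hence $\delta$ has at most one zero for $r<r^*$ and none for $r\geq r^*$. The signs are those near $V=0$.
\end{proof}

The next result carries this information through the Abel transform.

\begin{prop}\label{transfer}
Let $\mu\in\Lambda$ with $0<F<2$. If $\mu\notin\T$, then $\Delta>0$ on $(0,h_0)$. If $\mu\in\T$, then $\alpha,\beta>0$ at every zero of $\Delta$.
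\end{prop}

\begin{proof}
Fix $h\in(0,h_0)$ and put $\xi_h=(f_1/f_0)(h)$. Let $V_\xi$ be the level at which $f_1/f_0=\xi$, and let $g_\xi=\max(f_1-\xi f_0,0)$. By \eqref{order2}, $g_\xi'=u_1(1-\xi u_0/u_1)$ is positive and increasing for $V>V_\xi$. Thus $g_\xi$ is convex. Taylor's formula gives $f_2/m=\int g_\xi\,\delta(V_\xi)\,d\xi$.

For $\tau\geq0$ consider the functionals
\[
L^0(M)=\frac{W[M_1,M]}{M_1}(h)\qquad\text{and}\qquad L_\tau(M)=\frac{W[M_0,M_1,M]}{W[M_0,M_1]}(h)-\tau L^0(M).
\]
They annihilate $M_1$. Moreover $L_\tau(M_0)$ has the sign of $\tau$, and $L_0(M_2/m)$ has the sign of $\Delta(h)$. By \eqref{order2}, $L_\tau(M)=(M''+c_1M'+c_0M)(h)$ with $c_0>0$. So by \eqref{shift},
\[
L_\tau(\A g)=(\A[pg])''(h),\qquad\text{where }p=1-\tfrac23c_1(h-V)+\tfrac43c_0(h-V)^2 .
\]
Put $k_\tau(\xi)=L_\tau(\A g_\xi)$ and $k^0(\xi)=L^0(\A g_\xi)$ for $0\leq\xi<\xi_h$. The function $\A g_\xi(t)$ is $\mathscr C^1$, and its second derivative is $O\bigl((t-V_\xi)^{-1/2}\bigr)$. We may therefore differentiate twice under the integral sign, and get
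\begin{equation}\label{peano}
L_\tau(M_2/m)=\int_0^{\xi_h}k_\tau(\xi)\,\delta(V_\xi)\,d\xi .
\end{equation}

We now determine the sign of $k_\tau$. We have $k_\tau(0)=0$ and $k_\tau'(0)=-L_\tau(M_0)$. The second derivative of $g_\xi$ with respect to $\xi$ is a positive point mass at $V_\xi<h$, so $k_\tau''(\xi)$ has the sign of $p(V_\xi)$. Recall that $p$ is convex with $p(h)=1$. If $p\geq0$ on $(0,h)$, then $k_\tau$ is strictly convex. Otherwise $p$ has real roots $V'<V''<h$ with $V''>0$. Then $k_\tau$ is convex for $V_\xi<V'$ and concave for $V'<V_\xi<V''$. For $V_\xi\geq V''$ the function $pg_\xi$ is convex, and so $k_\tau(\xi)>0$. In both cases we conclude that $k_0>0$ on $(0,\xi_h)$. We also conclude that, for $\tau>0$, the function $k_\tau$ has at most one zero there, and is negative before it and positive after it. In the same way, $k^0$ is strictly concave and vanishes at both ends of $[0,\xi_h]$, so it is positive in between.

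If $\mu\notin\T$, then Proposition~\ref{shape} and \eqref{peano} with $\tau=0$ give $\Delta(h)>0$, since $\delta\not\equiv0$. Now let $\mu\in\T$ and $\Delta(h)=0$. Then \eqref{peano} forces $V^*<h$. Choose $\tau>0$ so that $k_\tau=k_0-\tau k^0$ vanishes at the point with $V_\xi=V^*$. The integrand in \eqref{peano} is then nonnegative, and so $L_\tau(M_2)>0$. The tangent combination $M$ has a triple zero at $h$. Hence $0=L_\tau(M)=L_\tau(M_2)-\beta L_\tau(M_0)$, and $\beta>0$.

Finally regard $\beta$ as a function of the point of tangency. With $X=M_1/M_0$ and $Z=M_2/M_0$, we have $\beta=Z-X\,dZ/dX$ and $d\beta/dX=-mX\Delta$. So $\beta$ is positive near $0$ and, as we have just proved, at all its critical points. It is therefore positive on $(0,h]$ whenever $\Delta(h)=0$. Then $Z/X$ decreases from $0$ on this interval, so that $Z(h)<0$ and $\alpha=(\beta-Z)/X>0$ at $h$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
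We count the zeros of $\Delta$ in $[0,h_0)$ and apply Lemma~\ref{reduction}.

Suppose that $F\geq2$. Then $m\nu<0$, so at a first zero $h$ of $\Delta$ we would have $\alpha,\beta>0$. By \eqref{fprime}, $-f'=\jump Y$ with $Y$ as in Proposition~\ref{first}, where $\lambda\geq1$ and $c=(1+\alpha)/\lambda$. Lemma~\ref{test} with $j=1$, applied to $-f$, gives $M''(h)<0$. This is a contradiction, and so $\Delta$ has no zeros.

Suppose that $F\leq0$. Again $m\nu<0$. The substitution
\[
(v,r,F,\lambda)\longmapsto(-v,\ 1-r,\ 1-F,\ 1-F)
\]
interchanges $a$ with $b$, as well as the two sides, and it preserves $B$, $V$ and $z^\lambda$. It turns \eqref{fprime} into $-f'=\jump Y$ with $Y$ as in Proposition~\ref{first}, now with $\lambda=F\geq1$ in the new parameters. As before, $\Delta$ has no zeros.

Suppose that $0<F<2$ and $\mu\notin\T$. By Proposition~\ref{transfer}, $\Delta$ has no zeros if $\nu>0$, and only the simple zero $h=0$ if $\nu=0$.

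Suppose that $\mu\in\T$. Then $\Delta(0)<0$, and Proposition~\ref{transfer} gives $\alpha,\beta>0$ at any zero $h$ of $\Delta$. If $\alpha r<F-1-r$, then Proposition~\ref{first} and Lemma~\ref{test} would give $M''(h)<0$, as above. Hence $\alpha r\geq F-1-r$, and Proposition~\ref{second}$(b)$ shows that $M'''(h)>0$. Thus $\Delta'>0$ at every zero of $\Delta$, and there is at most one.

We have proved that $\Cycl(\mu)\leq3$ on $\Lambda$, and that $\Cycl(\mu)=2$ if $F\geq2$ or $\nu>0$.

Now let $\mu\in\T$ with $D+F<1$, that is, $r>\lambda$. If $\Delta$ had no zero, then $M_2/M_0$ would be negative and decreasing, and so $M_2'=\A u_2<0$ on $(0,h_0)$. Up to a constant, $\Theta_2=-z^\lambda(v+1/\lambda)$ if $\lambda\neq0$, and $\Theta_2=-\log z-v$ if $\lambda=0$. If $F\leq1$, then $h_0=\infty$ and $u_2\to+\infty$. If $F>1$, then $h_0<\infty$ and
\[
u_2\sim\Bigl(\frac1\lambda-\frac1r\Bigr)z_-^\lambda\sim C(h_0-V)^{-1/2}\quad\text{as }V\to h_0,\text{ with }C>0.
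\]
In both cases $\A u_2\to+\infty$, a contradiction. So $\Delta$ has a zero, which is simple, and $\Cycl(\mu)=3$.

Finally, in the coordinates $(z,y)$ system \eqref{Loud} reads
\[
\dot z=yz,\qquad \dot y=(1-z)(1-r+rz)+Fy^2.
\]
Rescaling $z$ by the factor $-(1-r)/r$, and then $y$ and time, brings it to the same form with $r$ replaced by $1-r$ and with the two centers interchanged. So at most three limit cycles bifurcate from each annulus, center included. By Theorem~\ref{nests}, the total is at most four.
\end{proof}

We end with some comments on what Theorem~\ref{main} leaves open. First, for $\mu\in\T$ with $D+F\geq1$ we have not determined where the cyclicity drops from three to two. Second, the theorem concerns compact parts of the period annuli, and it does not count limit cycles that tend to the polycycles at their outer boundaries. Third, we have not proved \.Zo\l\k{a}dek's conjecture for the reversible systems with a single center. The main obstacle there is Lemma~\ref{compare}. It needs the function $Y$ to be decreasing on one side, and this fails when that side ends at a finite saddle, where $\omega l$ becomes unbounded.

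\end{document}
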